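# Closed embedded ancient mean curvature flows of every genus and of every type $\#_g(S^p\times S^q)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $p,q\ge1$ and $g\ge0$ we construct a closed, embedded, nonsoliton ancient mean curvature flow in $\mathbb R^{p+q+1}$ diffeomorphic to the connected sum of $g$ copies of $S^p\times S^q$. In particular, every closed orientable surface occurs in $\mathbb R^3$. The flows consist of concentric shrinking spheres joined by catenoidal necks, and their tangent flow at $-\infty$ is a round sphere with multiplicity.

## 1. Introduction

### Previous results

Bourni, Langford and Mramor [BLM] constructed closed, embedded, nonsoliton ancient flows in $\mathbb R^{n+1}$ diffeomorphic to $S^1\times S^{n-1}$, by perturbing a shrinking doughnut [A, DN]. Choi and Mantoulidis [CM] constructed ancient gradient flows out of unstable closed critical points. Chodosh, Choi, Mantoulidis and Schulze [CCMS] constructed one-sided ancient flows out of every compact or asymptotically conical shrinker.

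A closed flow obtained in this way has, for very negative times, the topology of a closed embedded shrinker. Besides spheres and doughnuts, the known closed shrinkers include:

- examples of type $S^1\times L$, for certain isoparametric hypersurfaces $L$ (McGrath [Mc], Riedler [R]);
- surfaces of large genus (Møller [Mø], Kapouleas–McGrath [KM]);
- doublings of $S^3$ with many necks (Kapouleas–Zou [KZ]);
- a nonrotational torus (Palasek [P]).

There are shrinkers of every genus in $\mathbb R^3$, but the other low genus examples are noncompact or not known to be compact; see [HMW, P]. By a different method, Mramor and Yudowitz [MY] joined two ancient pancakes to obtain a nonconvex ancient $n$-sphere for $n\ge3$.

To my knowledge, no closed embedded ancient flow of genus two was known in $\mathbb R^3$. Nor, in any dimension, was a simply connected closed embedded example known that is not a sphere.

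### New results

**Theorem 1.** *For all $p,q\ge1$ and $g\ge0$ there is a closed, connected, embedded ancient mean curvature flow in $\mathbb R^{p+q+1}$ diffeomorphic to $\#_g(S^p\times S^q)$. It is not a soliton, and it is not mean convex at very negative times.*

Here $g=0$ means the sphere. The theorem of [BLM] is the case $p=g=1$. The case $p=q=1$ gives every closed connected surface that embeds in $\mathbb R^3$. The case $p=q=2$ gives, up to homeomorphism, every closed simply connected hypersurface of $\mathbb R^5$ (see §7).

Theorem 1 follows from a general construction. Let $n\ge2$ and let $G\subset O(n+1)$ be a compact group, possibly finite. Call an orbit $O=Gp\subset S^n$ *isolated* if the stabilizer $G_p$ fixes no nonzero vector of $T_pS^n$ normal to $O$. Such an orbit is minimal, since its mean curvature vector is a fixed normal vector.

Let $N_1,\dots,N_\ell$ be nonempty finite unions of isolated orbits, with $N_i\cap N_{i+1}=\emptyset$. Assume one of the following.

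- **Case A.** All the orbits have codimension at least $3$ in $S^n$.
- **Case B.** $\ell=1$, and $N_1$ is a single orbit of codimension $2$.

Take copies $S_0,\dots,S_\ell$ of $S^n$. For each $i$, remove a thin tube about $N_i$ from both $S_{i-1}$ and $S_i$, and glue the two new boundaries by the identity. Call the resulting closed connected manifold $M(N_1,\dots,N_\ell)$.

**Theorem 2.** *In both cases there is a smooth, embedded, $G$-invariant mean curvature flow $\{M_t\}_{t<t_0}$ in $\mathbb R^{n+1}$, diffeomorphic to $M(N_1,\dots,N_\ell)$, with the following behaviour as $t\to-\infty$.*

1. *$M_t/\sqrt{-2nt}$ converges as a measure to $S^n$ with multiplicity $\ell+1$. The entropy of $M_t$ tends to $\ell+1$ times that of $S^n$.*
2. *$\max_{M_t}|A|=|t|^{1/2+o(1)}$, and the mean curvature of $M_t$ changes sign.*

*The flow is not a soliton.*

So for $n\ge3$ the shrinking sphere occurs with every multiplicity as the tangent flow at $-\infty$ of a closed connected embedded flow. In $\mathbb R^3$ our examples have entropy at most $8/e<3$, whatever their genus.

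### Method and conventions

We do not need a shrinker with the desired topology. Two concentric shrinking spheres approach each other as $t\to-\infty$, and we join them by necks whose size follows the gap. The small parameter is $1/|t|$, so the genus need not be large.

The matching condition in §3 is a parabolic version of the one in Kapouleas's linearized doubling (see [KM]). Ancient solutions of other flows were built by gluing in [BK, DPS]. The truncation of a nonlocal term in §3 and the blow-up argument in §5 follow ideas from parabolic gluing [CPM, DPW]. We use standard linear parabolic theory and heat kernel bounds freely.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We use the variables
$$t=-e^{-2n\tau},\qquad \sigma=e^{2n\tau}=1/|t|,\qquad T=|\tau|,$$
with $\tau$ very negative. The notation $\tilde O(\sigma^c)$ means a quantity bounded by $CT^C\sigma^c$.

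## 2. The equation and the catenoid

Give $S^n\times\mathbb R$ the product metric, and let $z$ be the second coordinate. Consider hypersurfaces $\Sigma_\tau\subset S^n\times\mathbb R$ with unit normal $\nu$, normal velocity $V$ and mean curvature $H=\operatorname{div}\nu$. Write $\nu_z=\langle\nu,\partial_z\rangle$, and set
$$M_t=\{\sqrt{-2nt}\,e^z\omega:(\omega,z)\in\Sigma_\tau\}.\tag{2.1}$$

With $\zeta=z+\log\sqrt{-2nt}$, the Euclidean metric is $e^{2\zeta}(g_{S^n}+d\zeta^2)$. So $M_t$ has mean curvature $e^{-\zeta}(H+n\nu_z)$ and normal velocity $e^{-\zeta}e^{2z}(V-n\nu_z)$. It is a mean curvature flow exactly when
$$\mathcal E:=V+H+(e^{2z}-1)(V-n\nu_z)=0.\tag{2.2}$$
For a graph $z=u$ with upward normal,
$$\sqrt{1+|\nabla u|^2}\;\mathcal E=e^{2u}u_\tau-\Delta u-n(e^{2u}-1)+\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}.\tag{2.3}$$
The linear part of this is $u_\tau-\Delta u-2nu$.

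For $m\ge2$ the catenoid $\mathcal C_m\subset\mathbb R^m\times\mathbb R$ is
$$\{(\xi,z):z=\pm F_m(r),\ r=|\xi|\ge1\},\qquad F_m(r)=\int_1^r\frac{ds}{\sqrt{s^{2m-2}-1}}.$$
As $r\to\infty$,
$$F_2(r)=\log(2r)+O(r^{-2}),\qquad F_m(r)=h_m+O(r^{2-m})\quad(m\ge3),\tag{2.4}$$
with $0<h_m<\infty$. The horizontal part of the normal has length $r^{1-m}$, and $|A|^2=m(m-1)r^{-2m}$.

Let $J=\Delta+|A|^2$ be the Jacobi operator. The catenoid has Morse index one ([FC] for $m=2$, [TZ] for $m\ge3$). Thus $J$ has one positive eigenvalue $\lambda$ on $L^2$, with a positive eigenfunction $Z=Z(r)$, and $J\le0$ on $Z^\perp$. Since $|A|\to0$ at infinity, $Z$ and its derivatives decay exponentially. "Even" and "odd" will always refer to $z\mapsto-z$.

**Lemma 3.** *Let $I$ be a closed unbounded interval, and let $\psi$ be a bounded continuous solution of $\psi_s=J\psi$ on $\mathcal C_m\times I$. Suppose that:*

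1. *$\psi$ is invariant under a subgroup of $O(m)$ with no nonzero fixed vector;*
2. *$\psi$ is a multiple of $Z$ at the left endpoint of $I$, if there is one;*
3. *$\int\psi Z=0$ at the right endpoint of $I$, if there is one;*
4. *either $m\ge3$ and $|\psi|\le Cr^{-\gamma}$ for some $\gamma>0$, or $m=2$ and $\psi$ is even.*

*Then $\psi=0$.*

*Proof.* The function $c(s)=\int\psi Z$ is bounded and satisfies $c'=\lambda c$. It vanishes, either by (3) or because $I$ is unbounded above. If $I$ has a left endpoint, then $\psi=0$ there by (2), and uniqueness of bounded solutions finishes the proof.

So suppose $\psi$ is ancient. Interior estimates on backward cylinders of radius comparable to $r$ give $|\partial_s^j\psi|\le C_jr^{-2j}$ for all $j$. Fix $j>m/4$. Then $v=\partial_s^j\psi$ is a solution that is bounded in $L^2$ and orthogonal to $Z$. By the spectral theorem,
$$\|Jv(s)\|_{L^2}=\|Je^{LJ}v(s-L)\|_{L^2}\le C/L\quad\text{for all }L>0.$$
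Hence $\partial_s^{j+1}\psi=0$. Being bounded and polynomial in $s$, the function $\psi$ is independent of $s$, so $J\psi=0$.

Expand $\psi$ in spherical harmonics on $S^{m-1}$. The degree one part vanishes by (1).

A coefficient $f$ of degree $l\ge2$ satisfies $Jf=l(l+m-2)r^{-2}f$. On each end this ODE has a regular singular point at infinity, with exponents $l$ and $2-m-l$. Since $f$ is bounded, $f=O(r^{2-m-l})$. The positive function $r^{1-m}$, which comes from horizontal translations, solves the equation with $l=1$. The quotient $f/r^{1-m}$ tends to zero at both ends, so it vanishes by the maximum principle.

Thus $\psi$ is rotationally symmetric, and $\psi=c_1\nu_z+c_2\langle(\xi,z),\nu\rangle$. The first field is odd and tends to $\pm1$ on the two ends. The second is even; it tends to $h_m$ if $m\ge3$, and is unbounded if $m=2$. In either case (4) gives $c_1=c_2=0$. ∎

## 3. The neck size in codimension two

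This section concerns Case B. Put $N=N_1$ and $r=\operatorname{dist}(\cdot,N)$. Because $F_2$ is unbounded, we need a solution of the heat equation on $S^n\setminus N$ whose singularity matches the catenoid.

**Lemma 4.** *For very negative $\tau$ there are a positive $C^8$ function $a(\tau)$, a $G$-invariant solution $w$ of $w_\tau=\Delta w$ on $S^n\setminus N$, and a constant $\theta>0$, such that:*

1. *$c/T\le a\le CT^C$, and $|a^{(j)}|\le Ca$ for $j\le8$;*
2. *$a\le w\le CT^C$ where $r\ge\sqrt\sigma/4$;*
3. *for small $r$,*
$$w=a\log\frac{2r}{\sigma a}+O\big(a(r+e^{\theta\tau})\big).$$

*Proof.* **Step 1: the solution with a given flux.** Let $p_s$ be the heat kernel of $S^n$. Put $\kappa=2\pi|N|/|S^n|$ and
$$K_s(x)=2\pi\int_Np_s(x,x')\,dx'-\kappa,$$
using counting measure if $n=2$. We have
$$|K_s|\le Cs^{-1}e^{-s},\qquad|\nabla K_s|\le Cs^{-3/2}e^{-s}.\tag{3.1}$$
For $s\le1$ this follows by integrating the Gaussian bounds over $N$, which has codimension two. For $s\ge1$ it holds because $K_s$ has mean zero and the first nonzero eigenvalue of $S^n$ is $n>1$. By symmetry, $K_s$ has a constant value $k(s)$ on $N$.

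The function $\Gamma=-\int_0^\infty K_s\,ds$ solves $\Delta\Gamma=2\pi\delta_N-\kappa$. Since $N$ is minimal, $\Delta r=1/r+O(r)$. So $\Gamma-\log r$ has bounded Laplacian near $N$, and is $C^1$ there. By symmetry,
$$\Gamma=\log r+\Gamma_0+O(r)$$
for a constant $\Gamma_0$.

Suppose that $a>0$ and $b$ are functions of $\tau$ with
$$b'=-\kappa a,\qquad|a'|\le Ca,\qquad a(\tau-s)\le C(1+s)^Ca(\tau)\quad(s\ge0).\tag{3.2}$$
Define
$$w=b-\int_0^\infty a(\tau-s)K_s\,ds=b+a\Gamma+R,\qquad R=\int_0^\infty\big(a(\tau)-a(\tau-s)\big)K_s\,ds.$$
Duhamel's formula gives $w_\tau-\Delta w=-2\pi a\,\delta_N$. By (3.1) and (3.2), $|R|+|\nabla R|\le Ca$. Therefore (3) will follow from
$$a\log\frac2{\sigma a}=b+\Gamma_0a+\int_0^\infty\big(a(\tau)-a(\tau-s)\big)k(s)\,ds+O(ae^{\theta\tau}).\tag{3.3}$$

**Step 2: solving (3.3).** Insert the factor $1-\chi(se^{\theta T})$ in the integral. By (3.1) and (3.2), this changes it by $O(ae^{\theta\tau})$. We solve the truncated equation exactly.

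Let $\tau_*=-T_*$, and let $\mathcal B$ be the closed ball of radius $1/2$ about the constant $1$ in $C_b^8((-\infty,\tau_*])$. For $y\in\mathcal B$ put
$$q=\frac y{2nT},\qquad b=\exp\Big(\kappa\int_\tau^{\tau_*}q\Big),\qquad a=qb.$$
These functions satisfy (1) and (3.2). After division by $b$, the truncated equation becomes
$$y=1+q\big(\log q+\log b+\Gamma_0-\log2\big)+\frac1{2nT}\int_0^\infty D_s[y]\,\big(1-\chi(se^{\theta T})\big)k(s)\,ds,\tag{3.4}$$
where
$$D_s[y](\tau)=y(\tau)-\frac T{T+s}\,y(\tau-s)\exp\Big(\kappa\int_{\tau-s}^\tau q\Big).$$

In the next estimates the constants are independent of $\theta\in(0,1]$ and of large $T_*$. We have $|\log q|+\log b\le C\log T$. So the second term on the right of (3.4) has $C^8_b$ norm, and Lipschitz constant on $\mathcal B$, at most $C\log T_*/T_*$.

Since $\int_{\tau-s}^\tau q\le\log(1+s)$, the map $D_s:\mathcal B\to C^8_b$ has norm and Lipschitz constant at most $C(1+s)^C$. The cutoff and its $\tau$-derivatives are bounded, and vanish for $s\le e^{-\theta T}$. Also
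$$\frac1T\int_{e^{-\theta T}}^\infty(1+s)^Cs^{-1}e^{-s}\,ds\le C(\theta+1/T).$$
So the last term of (3.4) has norm and Lipschitz constant at most $C(\theta+1/T_*)$.

Choose $\theta$ small and then $T_*$ large. The right side of (3.4) is then a contraction of $\mathcal B$, and its fixed point gives (3).

Finally, $b=2nTa/y\ge\frac43nTa$. Where $r\ge\sqrt\sigma/4$ we have $-nT-C\le\Gamma\le C$. Hence $a(nT/3-C)\le w\le CT^C$ there, which gives (2). ∎

## 4. The approximate solution

### Definition

A *neck* is a pair $(i,O)$, where $O$ is an orbit in $N_i$. We denote it simply by $O$, and write $m$ for its codimension and $r$ for the distance to it. Define:

| | $\varepsilon$ | $\varepsilon_O$ | $z_O$ | $U$ |
|---|---|---|---|---|
| Case A | $\sigma$ | $\sigma/(2h_m)$ | $(i-\frac12)\sigma$ | $\sigma/2$ |
| Case B | $\sigma a$ | $\sigma a$ | $0$ | $\sigma w$ |

In both cases $\varepsilon^{\pm1}=\tilde O(\sigma^{\pm1})$ and $|\varepsilon'|\le C\varepsilon$. The functions $z_O\pm U$ solve $u_\tau=\Delta u+2nu$ away from $O$. For $r\ge\varepsilon_O$ put
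$$u_O=\chi(r/\sqrt\sigma)\,\varepsilon_OF_m(r/\varepsilon_O)+\big(1-\chi(r/\sqrt\sigma)\big)U.$$

In Case B let $\Sigma_\tau=\{z=\pm u_O,\ r\ge\varepsilon\}$.

In Case A start with the sheets $\{z=i\sigma\}$, $0\le i\le\ell$. For each neck $(i,O)$, replace the parts of sheets $i-1$ and $i$ over $\{r\le2\sqrt\sigma\}$ by $\{z=z_O\pm u_O,\ \varepsilon_O\le r\le2\sqrt\sigma\}$. This piece lies in the slab between the two sheets. The modifications made to any one sheet are disjoint, because $N_i\cap N_{i+1}=\emptyset$.

In both cases $\Sigma_\tau$ is embedded, $G$-invariant, and diffeomorphic to $M(N_1,\dots,N_\ell)$. Outside the parts $r<2\varepsilon_O$ of the necks it is a union of graphs over $S^n$, separated vertically by at least $c\varepsilon$. We call this the *graphical part*.

On each sheet, let $r$ be the distance to the nearest orbit at which that sheet has a neck. Fix a small $r_0>0$. Let $\rho\le1$ be a smooth nondecreasing function of $r$, equal to $r$ for $r\le r_0$ and constant for $r\ge2r_0$. Then $\rho\ge c\varepsilon$ on $\Sigma_\tau$.

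### Coordinates and norms

Fix $p\in O$. Choose coordinates $y$ on $O$ that are orthonormal at $p$, and a smooth family $g_y\in G$ with $g_0=1$ taking $p$ to the point $y$. Identify the normal space at $p$ with $\mathbb R^m$, and use the coordinates
$$(y,\xi)\mapsto g_y\exp_p\xi.\tag{4.1}$$
In these coordinates $r=|\xi|$, the metric is Euclidean up to $O(|y|+|\xi|)$, and $G$-invariant functions do not depend on $y$. By symmetry it is enough to make estimates near $y=0$. The part $r\le\sqrt\sigma$ of the neck is exactly a piece of $\mathbb R^{n-m}\times\varepsilon_O\mathcal C_m$, translated to height $z_O$.

A *rescaled chart* at $x\in\Sigma_\tau$ is obtained by dividing lengths by $\rho(x)$ and times by $\rho(x)^2$, and taking a backward parabolic cylinder in $\Sigma$ of small fixed radius. Values of functions are not rescaled.

By Lemma 4 and interior estimates, $U=\tilde O(\sigma)$ in rescaled $C^8$ where $r\ge\sqrt\sigma/2$. So the height $u$ of the graphical part satisfies
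$$\rho^{j-1}|\nabla^ju|\le C\varepsilon/\rho+\tilde O(\sigma^{1/2})\qquad(1\le j\le8).\tag{4.2}$$
Moreover $V=\tilde O(\sigma)$ where $\rho\le\sqrt\sigma$, and $\rho^2V=\tilde O(\sigma)$ elsewhere. It follows that $\Sigma$ is a graph with uniformly bounded $C^8$ norm in every rescaled chart. In $C^4$ of these charts,
$$z=\tilde O(\sigma),\qquad\rho V=\tilde O(\sigma^{1/2}),\qquad\rho^2(1-\nu_z^2)=\rho^2|\nabla z|^2=\tilde O(\sigma^2).\tag{4.3}$$
The curvature bound $|A|\le C/\varepsilon$ and the separation of the sheets show that $\Sigma_\tau$ has normal injectivity radius at least $c\varepsilon$.

For $j=0,2$, let $|f|_{j,\tau}$ be the supremum, over the rescaled charts at points of $\Sigma_\tau$, of the parabolic Hölder norm $C^{j+1/2,\,j/2+1/4}$ of $f$. For functions defined for $\tau\le\tau_0$, put
$$\|f\|_{j,c}=\sup_{\tau\le\tau_0}\sigma^{-c}|f|_{j,\tau}.$$

### The error and the nonlinear terms

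**Lemma 5.** *For some $\delta\in(0,1/4)$, the quantity (2.2) of $\Sigma$, denoted $\mathcal E_0$, satisfies $|\rho^2\mathcal E_0|_{0,\tau}\le C\sigma^{1+\delta}$.*

*Proof.* Where $\rho\ge2\sqrt\sigma$, the height solves the linear part of (2.3). The remaining terms give $\rho^2\mathcal E_0=\tilde O(\sigma^2)$.

Next consider the exact catenoid $z=z_O\pm\varepsilon_OF_m(r/\varepsilon_O)$ for $r\le3\sqrt\sigma$. A hypersurface defined by a curve in the $(r,z)$-plane has mean curvature equal to the curvature of the curve plus $\langle\nu,\nabla r\rangle\Delta_{S^n}r$. Since $\mathcal C_m$ is minimal,
$$H=\langle\nu,\nabla r\rangle\Big(\Delta_{S^n}r-\frac{m-1}r\Big)=O(\varepsilon/r).$$
Also $V$ and $z$ are $\tilde O(\sigma)$. So $\rho^2\mathcal E=\tilde O(\sigma^{3/2})$ for this hypersurface. These estimates also hold for the first derivatives in rescaled charts.

On the annulus $\sqrt\sigma/2\le r\le3\sqrt\sigma$, (2.4) and Lemma 4(3) give
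$$U-\varepsilon_OF_m(r/\varepsilon_O)=O(\sigma^{1+3\delta})$$
for some small $\delta>0$. This difference is $\tilde O(\sigma)$ in rescaled $C^8$. By interpolation it is $O(\sigma^{1+\delta})$ in rescaled $C^4$. By (2.3), replacing the exact catenoid by $\Sigma$ changes $\rho^2\mathcal E$ by $O(\sigma^{1+\delta})$ in the required norm. ∎

From now on fix
$$\eta=\delta/4,\qquad\alpha=1+2\eta,\qquad\beta=1+3\eta,\qquad\gamma=\eta/2.$$
Let $D_\tau$ be the time derivative along the normal trajectories of $\Sigma_\tau$, and let
$$P=D_\tau-\Delta_{\Sigma_\tau}-|A|^2-2n.$$
Let $\mathcal E(\phi)$ be the quantity (2.2) of the normal graph $\exp(\phi\nu)$, pulled back to $\Sigma_\tau$. Define $Q$ by
$$\mathcal E(\phi)=\mathcal E_0+P\phi+Q(\phi),$$
so that $Q(0)=0$.

**Lemma 6.** *If $\|\phi\|_{2,\alpha},\|\psi\|_{2,\alpha}\le1$, then*
$$\|\rho^2(Q(\phi)-Q(\psi))\|_{0,\beta}\le o(1)\,\|\phi-\psi\|_{2,\alpha}\qquad\text{as }\tau_0\to-\infty.$$

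*Proof.* Work in a rescaled chart. There the graph has height $\phi/\rho(x)=\tilde O(\sigma^{2\eta})$. Its normal, rescaled velocity and rescaled mean curvature are smooth functions of the parabolic 2-jet of this height, with uniform bounds.

The linearization of $V+H$ is $D_\tau-\Delta-|A|^2-\operatorname{Ric}(\nu,\nu)$. By Taylor's formula, $\rho^2$ times the remainder has Lipschitz constant $\tilde O(\sigma^{2\eta})$ from $|\cdot|_{2,\tau}$ to $|\cdot|_{0,\tau}$. By (4.3),
$$\rho^2\operatorname{Ric}(\nu,\nu)=(n-1)\rho^2(1-\nu_z^2)=\tilde O(\sigma^2).$$

Write the last term of (2.2) as $Y(\phi)B(\phi)$. Here $Y(\phi)=e^{2(z+\phi\nu_z)}-1$, and $B(\phi)$ is the value of $V-n\nu_z$ on the graph. By (4.3),
$$Y(\phi)=\tilde O(\sigma),\qquad Y(\phi)-Y(\psi)=(2\nu_z+\tilde O(\sigma))(\phi-\psi),$$
$$\rho^2B(\phi)=-n\rho^2\nu_z+\tilde O(\sigma^{1/2}),\qquad|\rho^2(B(\phi)-B(\psi))|_{0,\tau}\le C|\phi-\psi|_{2,\tau}.$$
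Using $\rho^2(1-\nu_z^2)=\tilde O(\sigma^2)$ again, we see that $\rho^2(Y(\phi)B(\phi)+2n\phi)$ has Lipschitz constant $\tilde O(\sigma^{1/2})$.

Altogether $|\rho^2(Q(\phi)-Q(\psi))|_{0,\tau}\le\tilde O(\sigma^{2\eta})|\phi-\psi|_{2,\tau}$. Since $\beta-\alpha=\eta$, the lemma follows. ∎

## 5. The linear problem

**Proposition 7.** *There is $C$ such that the following holds for all sufficiently negative $\tau_0$. For every $G$-invariant $f$ with $\|\rho^2f\|_{0,\beta}<\infty$ there is a $G$-invariant solution of $P\phi=f$ on $(-\infty,\tau_0]$ with*
$$\|\phi\|_{2,\alpha}\le C\|\rho^2f\|_{0,\beta}.$$

We control $\phi$ by barriers away from the necks, and by Lemma 3 on the necks.

**Lemma 8.** *For a large fixed $\Lambda$ and all sufficiently negative $\tau$:*

1. *On $\{\rho\ge\Lambda\varepsilon\}$ there is a function $\Phi$ with $P\Phi\ge\sigma^\beta\rho^{-2}$ and $\sigma^\alpha(\varepsilon/\rho)^\gamma\le\Phi\le C\sigma^\alpha$. In Case A, also $\Phi\le C\sigma^\alpha(\varepsilon/\rho)^\gamma$.*
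2. *In Case B, on $\Sigma_\tau\cap\{z\ge0\}$ there is a function $\Psi$ with $P\Psi\ge\sigma^\beta\rho^{-2}$ and $0\le\Psi\le C\sigma^\alpha$.*

*Proof.* Put $\mu=2n(\alpha-1)>0$, so that
$$P(\sigma^\alpha h)=\sigma^\alpha(D_\tau-\Delta-|A|^2+\mu)h.$$
We will use that $\sigma^{1/3}=o(\varepsilon^\gamma)$ and $\sigma^\beta=o(\sigma^\alpha\varepsilon^\gamma)$.

On restrictions of ambient functions, $D_\tau=\partial_\tau+V\partial_\nu$. So by (4.2) and (4.3), on the graphical part,
$$\rho^2(D_\tau-\Delta-|A|^2)=\rho^2(\partial_\tau-\Delta_{S^n})+O(\varepsilon^2/\rho^2+\sigma^{1/3}).\tag{5.1}$$
The last term denotes a spatial operator of order two whose coefficients in rescaled charts have that size.

*(1), Case A.* Let $h=\rho^{-\gamma}+C_0$ and $\Phi=\sigma^{\alpha+\gamma}h$. Near an orbit,
$$-\Delta_{S^n}r^{-\gamma}=\big(\gamma(m-2-\gamma)+O(r)\big)r^{-\gamma-2},$$
and $m-2-\gamma>0$. So for large $C_0$ we have $(\mu-\Delta_{S^n})h\ge c\rho^{-2}h$ everywhere. The error in (5.1) contributes at most $C(\Lambda^{-2}+\sigma^{1/3})\rho^{-2}h$. For large $\Lambda$ we obtain $P\Phi\ge\frac c2\rho^{-2}\Phi\ge\sigma^\beta\rho^{-2}$. The bounds on $\Phi$ hold because $\varepsilon=\sigma$ and $\rho\le1$.

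*(1), Case B.* Let $v=\rho^\gamma+(\varepsilon/\rho)^\gamma\le2$ and $\Phi=\sigma^\alpha(C_0-v)$. For small $\rho$ we have $\Delta_{S^n}v\ge\frac12\gamma^2\rho^{-2}v$. Also $|\partial_\tau v|\le C$. So for large $C_0\ge3$,
$$(\partial_\tau-\Delta_{S^n}+\mu)(C_0-v)\ge c\rho^{-2}v.$$
The error in (5.1) contributes at most
$$C(\varepsilon^2/\rho^2+\sigma^{1/3})\rho^{-2}\le C(\Lambda^{\gamma-2}+o(1))\rho^{-2}v.$$
For large $\Lambda$ we obtain $P\Phi\ge\frac c2\sigma^\alpha\varepsilon^\gamma\rho^{-2}\ge\sigma^\beta\rho^{-2}$.

*(2).* Orient the upper half by the upward normal. Let $h=\rho^\gamma-\varepsilon^\gamma\ge0$ and
$$\Psi=\sigma^\alpha(C_1\nu_z-h).$$
Where $\rho\le\sqrt\sigma$ we have $\nu_z=(1-\varepsilon^2/\rho^2)^{1/2}\ge h$. Elsewhere $\nu_z\ge1/2$. So $\Psi\ge0$ if $C_1\ge2$.

We claim that
$$\rho^2(D_\tau-\Delta-|A|^2)\nu_z=O(\sigma^{1/3}).\tag{5.2}$$
The term $D_\tau\nu_z=-\langle\nabla V,\partial_z\rangle$ is controlled by (4.3). Where $\rho\le\sqrt\sigma$, the rescaled ambient metric is Euclidean up to $O(\sqrt\sigma)$, and $J\nu_z=0$ on the catenoid. Where $\rho\ge\sqrt\sigma$, both $1-\nu_z$ and $\rho^2|A|^2$ are $\tilde O(\sigma)$ in rescaled charts. This proves (5.2).

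On $\mathcal C_2$ one has
$$\Delta r^\gamma=\big(\gamma^2+\gamma(1-\gamma)r^{-2}\big)r^{\gamma-2}.$$
Use this where $\rho\le\sqrt\sigma$, and compare with $\Delta_{S^n}$ by (4.2) where $\rho\ge\sqrt\sigma$. This gives $\Delta\rho^\gamma\ge\frac12\gamma^2\rho^{\gamma-2}$ on $\{\rho\le r_1\}$, for a small fixed $r_1$.

Finally $|D_\tau h|\le o(1)\rho^{\gamma-2}+C\varepsilon^\gamma$ and $|A|^2h\ge0$. Therefore
$$\sigma^{-\alpha}P\Psi\ge C_1\mu\nu_z+\Delta\rho^\gamma-C\rho^\gamma-(1+C_1)\,o(1)\,\rho^{\gamma-2}.$$
Decrease $r_1$ so that $C\rho^\gamma$ is absorbed on $\{\rho\le r_1\}$. Then take $C_1$ large to handle $\{\rho\ge r_1\}$, and lastly take $\tau$ very negative. We get $P\Psi\ge c\sigma^\alpha\rho^{\gamma-2}\ge\sigma^\beta\rho^{-2}$. ∎

*Proof of Proposition 7.* On the neck $O$ let $Z_O=\chi(2r/\sqrt\sigma)Z(r/\varepsilon_O)$, extended by zero to $\Sigma_\tau$. Identify the slice $\{y=0,\ r\le\sqrt\sigma\}$ of this neck with a piece of $\mathcal C_m$ by
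$$(\xi,z)\mapsto(\xi,z-z_O)/\varepsilon_O.\tag{5.3}$$
Using this identification, put $\pi_O(\phi)=\int_{\mathcal C_m}\phi Z_O$. For $\tau_1\le\tau_0-1$ consider the problem
$$P\phi=f\ \text{ on }[\tau_1,\tau_0],\qquad\phi(\tau_1)=\sum_Oc_OZ_O,\qquad\pi_O(\phi(\tau_0))=0\ \text{ for all }O,\tag{5.4}$$
where the constants $c_O$ are unknown. Its solutions are $G$-invariant, by uniqueness for the initial value problem.

**Step 1: an a priori estimate.** Let $K=\sup\sigma^{-\beta}\rho^2|f|$. We claim that if $\tau_0$ is sufficiently negative, every solution of (5.4) satisfies
$$|\phi|\le CK\sigma^\alpha,\tag{5.5}$$
with $C$ independent of $\tau_0$ and $\tau_1$.

Let $S$ be the maximum of $\sigma^{-\alpha}|\phi|$ over $\{\rho\le\Lambda\varepsilon,\ \tau_1\le\tau\le\tau_0\}$. Evaluating at the waists of the necks gives $|c_O|\le CS\sigma(\tau_1)^\alpha$. Since $Z$ decays exponentially, $|\phi|\le CS\Phi$ on the parabolic boundary of $\{\rho\ge\Lambda\varepsilon\}$. The maximum principle gives
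$$|\phi|\le C(S+K)\Phi\quad\text{on }\{\rho\ge\Lambda\varepsilon\}.\tag{5.6}$$

In Case B, $P$ commutes with $z\mapsto-z$, and the initial data are even. So the odd part of $\phi$ vanishes at time $\tau_1$ and on $\{z=0\}$. Comparison with $K\Psi$ gives
$$|\phi_{\rm odd}|\le CK\sigma^\alpha.\tag{5.7}$$

By (5.6) it remains to prove $S\le CK$. If this fails, there are solutions $\phi_j$ on intervals $[\tau_1^j,\tau_0^j]$ with $\tau_0^j\to-\infty$, $S_j=1$ and $K_j\to0$. Let $S_j$ be attained at time $\tau^j$. After passing to a subsequence and applying $G$, it is attained in the slice $y=0$ of a fixed neck $O$.

Use (5.3) and the time variable $s=(\tau-\tau^j)/\varepsilon_O(\tau^j)^2$ to regard
$$\psi_j=\sigma(\tau^j)^{-\alpha}\phi_j$$
as a function on a piece of $\mathcal C_m\times\mathbb R$. These pieces exhaust $\mathcal C_m$ in space. Along a subsequence, the time intervals converge to a closed unbounded interval $I\ni0$.

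Since $\phi_j$ is independent of $y$, the function $\psi_j$ solves a parabolic equation on the slice. Its coefficients converge locally to those of $\partial_s-J$, and its right side tends to zero locally uniformly. For bounded $s$ we have $\sigma(\tau)/\sigma(\tau^j)\to1$, so (5.6) bounds $\psi_j$ by a fixed constant.

By parabolic $L^p$ estimates, a subsequence converges locally uniformly to a bounded solution $\psi$ of $\psi_s=J\psi$ on $\mathcal C_m\times I$. The convergence holds up to a finite endpoint of $I$; at a left endpoint this uses the smooth convergence of the initial data. Since $S_j=1$ is attained in a fixed compact set, $\psi(\cdot,0)\not\equiv0$.

We check the hypotheses of Lemma 3. The limit is $G_p$-invariant and $O$ is isolated, which gives (1). The initial condition in (5.4) gives (2). The terminal condition gives (3), by dominated convergence. Condition (4) follows from (5.6) in Case A, and from (5.7) in Case B. So $\psi=0$, a contradiction. This proves (5.5).

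**Step 2: existence.** For each vector $(c_O)$ the initial value problem in (5.4) has a unique solution. The terminal conditions then form a square linear system for $(c_O)$. By (5.5) with $f=0$, this system has trivial kernel. So (5.4) is solvable.

Schauder estimates in rescaled charts, together with (5.5), give
$$|\phi|_{2,\tau}\le C\sigma^\alpha\|\rho^2f\|_{0,\beta}\qquad(\tau_1+1\le\tau\le\tau_0).$$
Let $\tau_1\to-\infty$ and pass to a locally convergent subsequence. ∎

## 6. Proof of Theorem 2

By Lemma 5, $\|\rho^2\mathcal E_0\|_{0,\beta}\le C\sigma(\tau_0)^\eta$. Put $\phi_0=0$. Using Proposition 7, solve successively
$$P\phi_1=-\mathcal E_0,\qquad P(\phi_{j+1}-\phi_j)=-\big(Q(\phi_j)-Q(\phi_{j-1})\big).$$
If $\tau_0$ is sufficiently negative, Lemma 6 and induction give $\|\phi_{j+1}-\phi_j\|_{2,\alpha}\le2^{-j-1}$. Summing the equations gives $P\phi_{j+1}=-\mathcal E_0-Q(\phi_j)$. So $\phi_j$ converges to a $G$-invariant function $\phi$ with
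$$\mathcal E(\phi)=0,\qquad|\phi|_{2,\tau}\le\sigma^{1+2\eta}=o(\varepsilon).$$

The normal injectivity radius of $\Sigma_\tau$ is at least $c\varepsilon$, so the normal graph of $\phi$ is embedded. By (2.1) it defines an embedded ancient mean curvature flow $M_t$ diffeomorphic to $M(N_1,\dots,N_\ell)$. The flow is smooth by parabolic regularity.

*The limit at $-\infty$.* Away from the orbits, $M_t/\sqrt{-2nt}$ consists of $\ell+1$ graphs converging to $S^n$ in $C^2$. The part over the $s$-neighbourhood of the orbits has area $O(s^2)+o(1)$. This gives the convergence of measures.

*Entropy.* The entropy is the supremum over $x_0$ and $s>0$ of
$$F(M;x_0,s)=(4\pi s)^{-n/2}\int_Me^{-|x-x_0|^2/4s}.$$
Huisken's monotonicity formula [H] gives $F(M_t;x_0,s)\le F(M_{t'};x_0,s+t-t')$ for $t'<t$. As $t'\to-\infty$, the right side tends to $(\ell+1)F(\sqrt{2n}\,S^n;0,1)$, which is $\ell+1$ times the entropy of the sphere. The quantity $F(M_t;0,-t)$ has the same limit as $t\to-\infty$. This proves (1).

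*Curvature.* The maximal curvature of $\Sigma_\tau$, and hence of the normal graph, is comparable to $1/\varepsilon$. So $\max_{M_t}|A|$ is comparable to $|t|^{-1/2}/\varepsilon=|t|^{1/2+o(1)}$.

Away from the orbits, the mean curvature vectors of two consecutive sheets both point towards the origin. The region enclosed by $M_t$ lies on the inner side of one of these sheets and on the outer side of the other. So the mean curvature changes sign, which proves (2).

Finally, the scale invariant quantity $\operatorname{diam}(M_t)\max|A|$ tends to infinity as $t\to-\infty$. It would be constant for a flow moving by rigid motions and dilations, so the flow is not a soliton. ∎

## 7. Topology

*Proof of Theorem 1.* Let $n=p+q$, and assume $p\le q$.

**The case $p=q=1$.** Let $G\subset SO(3)$ be generated by $\operatorname{diag}(1,-1,-1)$ and the rotation by $2\pi/(g+1)$ about the $x_3$-axis. The orbit $N_1$ of $e_1$ consists of $g+1$ points. It is isolated, because the first generator acts as $-1$ on $T_{e_1}S^2$. Case B applies. Two spheres joined by $g+1$ necks form a surface of genus $g$.

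**The case $q\ge2$, $g=0$.** Apply Case A with $\ell=1$, $G=O(n)$, and $N_1$ a point fixed by $G$.

**The case $q\ge2$, $g\ge1$.** Write
$$\mathbb R^{n+1}=\mathbb R^p\oplus\mathbb R^p\oplus\mathbb R^{q-p+1},\qquad G=O(p)\times O(p)\times O(q-p+1).$$
Let $O'$ and $O''$ be the unit spheres of the first two summands. They are disjoint orbits of codimension $q+1\ge3$. They are isolated, because each stabilizer contains an element acting as $-1$ on the normal space. Apply Case A with $\ell=g$, taking $N_i=O'$ for odd $i$ and $N_i=O''$ for even $i$.

The complement in $S^n$ of an open tube about $O'$ or $O''$ is $D^p\times S^q$, whose double is $S^p\times S^q$. Both orbits lie in the equator $\{x_{n+1}=0\}$, and a small ambient isotopy pushes them into opposite open hemispheres. So they are separated by a standard $(n-1)$-sphere.

Cut each of $S_1,\dots,S_{g-1}$ along this sphere and cap off with balls. The result is $g$ disjoint copies of the double. Hence $M(N_1,\dots,N_g)\cong\#_g(S^p\times S^q)$. Orientations do not matter here, since $S^p\times S^q$ has an orientation-reversing diffeomorphism. ∎

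**Corollary 9.**

1. *Every smooth closed simply connected embedded hypersurface of $\mathbb R^5$ is homeomorphic to the time slices of a closed embedded ancient flow in $\mathbb R^5$.*
2. *Every finitely generated abelian group is $H_2(M_t;\mathbb Z)$ for a closed connected embedded ancient flow in $\mathbb R^{n+1}$, for all sufficiently large $n$.*

*Proof.* (1) Such a hypersurface is spin and bounds, so its intersection form is even with signature zero. The form is therefore a sum of hyperbolic planes. By Freedman's theorem [F], a smooth closed simply connected 4-manifold is determined up to homeomorphism by its intersection form. So the hypersurface is homeomorphic to some $\#_g(S^2\times S^2)$, and Theorem 1 applies.

(2) The trivial group is realized by the sphere. Otherwise, write the group as a sum of cyclic groups.

For each summand $\mathbb Z$, take $SO(2)$ acting on $\mathbb R^2$, with the unit circle as orbit. For each summand $\mathbb Z/d$, take $U(2)$ acting on $\operatorname{Sym}^d\mathbb C^2$, with the orbit $S^3/\mathbb Z_d$ of $e_1^d$. The stabilizer of $e_1^d$ contains the circle $\operatorname{diag}(1,e^{i\vartheta})$. The fixed space of this circle is $\mathbb Ce_1^d$, which contains no nonzero vector tangent to the sphere and normal to the orbit.

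Let $G$ be the product of these groups and $O(k)$, $k\ge5$, acting on the direct sum of these spaces and $\mathbb R^k$. Each factor contains an element acting as $-1$ on its own summand, so the chosen orbits are isolated. Their union $N_1$ has codimension at least $4$, and $H_1(N_1)$ is the given group.

Apply Case A with $\ell=1$. The manifold $M$ is the double of the complement $W$ of a tube about $N_1$, and $W$ is 2-connected by general position. Since $M$ retracts onto $W$,
$$H_2(M)\cong H_2(M,W)\cong H_2(W,\partial W)\cong H_2(S^n,N_1)\cong H_1(N_1).\qquad∎$$
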